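# Exponential-algebraic closedness for simple abelian varieties, and for products of non-isogenous factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Abelian Exponential-Algebraic Closedness Conjecture for every simple complex abelian variety, with Zariski density of the solutions. More generally, let $A$ be an abelian variety with no repeated simple factor. We prove Zariski density of exponential points on every rotund subvariety of $\operatorname{Lie}A\times A$ that satisfies one further dimension condition. The method adapts the Peterzil–Starchenko description of Hausdorff limits by definable sets over nonstandard parameters.

## 1. Introduction

Let $A$ be a complex abelian variety of dimension $g$, with Lie algebra $\mathfrak a$ and exponential map $\exp:\mathfrak a\to A$. Let $V\subseteq\mathfrak a\times A$ be an irreducible closed subvariety. A point $(z,w)\in V$ is *exponential* if $w=\exp z$.

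The variety $V$ is *rotund* if, for every abelian subvariety $B$, its image in $(\mathfrak a/\operatorname{Lie}B)\times(A/B)$ has dimension at least $\dim A/B$. It is *free* if, for every $B\ne A$, its projections to $\mathfrak a/\operatorname{Lie}B$ and to $A/B$ are both nonconstant.

The following abelian form of Zilber's conjecture originates in Bays–Kirby [BK]. It is stated in [AKM, G1].

**Conjecture.** Every free and rotund $V$ contains an exponential point.

### Previous results

The best results I know for abelian varieties all restrict the shape of $V$.

- Aslanyan, Kirby and Mantova [AKM] treat varieties that project dominantly to $\mathfrak a$.
- Gallinaro [G1] treats products $L\times W$ with $L$ a linear subspace.
- Noguchi [No, Theorem 4.2] treats products $Z\times D$ with $D$ an ample divisor.

These results leave the conjecture open even for simple $A$. For algebraic tori there are related special cases [BM, MM, G2]. The modular analogue was recently proved by Aslanyan [As], using Ratner's theorems.

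### New results

**Theorem A.** *The conjecture holds for every simple abelian variety $A$. More precisely, if $\dim V\ge g$ and $V$ is not of the form $\{z\}\times A$, then the exponential points are Zariski dense in $V$.*

Call $A$ *multiplicity-free* if it is isogenous to a product of pairwise non-isogenous simple abelian varieties.

**Theorem B.** *Let $A$ be multiplicity-free and let $V$ be rotund. Assume:*

$(*)$ *for all abelian subvarieties $B'\subsetneq B$ of $A$, the image of $V$ in $(\mathfrak a/\operatorname{Lie}B')\times(A/B)$ has dimension greater than $\dim A/B$.*

*Then the exponential points are Zariski dense in $V$.*

Condition $(*)$ is automatic for each $B$ at which the rotundity inequality is strict. For $B=A$ it follows from freeness.

**Theorem C.** *Let $A$ be multiplicity-free.*

1. *If $A$ has at most two simple factors, the conjecture holds for $A$.*
2. *For every rotund $V$ and almost every $a\in A$, the translate $V-(0,a)$ contains an exponential point.*

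For example, let $\wp_1,\dots,\wp_4$ belong to pairwise non-isogenous elliptic curves. The system
$$\wp_1(x)+\wp_2(y)=\wp_3(xy),\qquad \wp_4\bigl(\wp_1(x)\wp_2(y)\bigr)=x+y$$
has a Zariski dense set of solutions in $\mathbb C^2$. Indeed, the associated fourfold has a two-dimensional image for each single factor, and a four-dimensional image for each set of at least two factors.

I do not prove the conjecture for powers of a simple abelian variety, so no quasiminimality statement follows. For three or more factors, $(*)$ excludes some free and rotund varieties.

### Method

Peterzil and Starchenko [PS] study Hausdorff limits modulo a lattice by taking standard parts of sets definable over nonstandard parameters. Near a generic point, a "long" set of this kind looks like a coset of a standard subgroup, its $\mu$-stabilizer. The closure of that subgroup modulo the lattice controls the limit.

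We apply this idea to pieces of the manifold on which some of the equations $w_i=\exp z_i$ already hold. The standard subgroup is a linear space $L$, and Sections 3 and 4 solve the resulting limit problem.

With several factors, the coordinates $z_i$ vary at incomparable speeds, and the limit can lose rotundity. Section 5 shows that some block of equations can still be solved while leaving enough variation for the remaining ones. Section 6 iterates this step.

## 2. Notation and Ax's theorem

Until Section 7, let $A=A_1\times\dots\times A_m$, where the $A_i$ are simple and pairwise non-isogenous. Every abelian subvariety is then a subproduct $A_I$, with $I\subseteq[m]=\{1,\dots,m\}$. We use the corresponding notation $\mathfrak a_I,g_I,z_I,w_I,\operatorname{pr}_I$, and fix linear coordinates on each $\mathfrak a_i$. The results of Sections 2–4 apply equally to every $A_I$.

For a tuple $f$ of rational maps on an irreducible variety, $\operatorname{td}(f)$ denotes the dimension of its image. We write $\operatorname{td}(f/F)$ for transcendence degree over a field $F$.

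**Ax's theorem** ([Ax]; [Ki, Theorem 3.8]). *Let $Y$ be a connected complex manifold and let $z:Y\to\mathfrak a_I$ be holomorphic, with no $z_i$ constant. Then the Zariski closure of the image of $(z,\exp z)$ has dimension at least $g_I+\operatorname{rank}dz$.*

A *system* is a smooth irreducible variety $X$ with morphisms $z:X\to\mathfrak a$ and $w:X\to A$. Put $\delta=w-\exp z$. The differential $d\delta$ is algebraic. The system is *rotund* if $\operatorname{td}(z_I,w_I)\ge g_I$ for all $I$.

Let $Y$ be a connected submanifold of a fibre of $\delta$. Let $I$ be the set of $i$ for which $z_i|_Y$ is nonconstant. Then
$$\dim Y^{\rm Zar}\ge g_I+\dim Y.\tag{2.1}$$
To see this, let $r$ be the rank of $dz|_Y$. By Ax's theorem, the image of $Y^{\rm Zar}$ under $(z,w)$ has dimension at least $g_I+r$. Its general fibres have dimension at least $\dim Y-r$.

The first assertion of the next lemma is well known; compare [G1].

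**Lemma 2.1.** *On a rotund system, $\delta$ is a submersion on a dense Zariski open set. If $\operatorname{td}(z_I,w_I)>g_I$ for every nonempty $I$, then on a dense Zariski open set no $dz_i$ vanishes on $\ker d\delta$.*

*Proof.* Let $k\ge\dim X-g$ be the generic dimension of $\ker d\delta$. Let $J$ be the set of $i$ for which $dz_i$ generically vanishes on this kernel. The germ of the fibre of $\delta$ at a general point lies in a fibre of $(z_J,w_J)$. By (2.1),
$$\dim X-\operatorname{td}(z_J,w_J)\ge g-g_J+k.$$
Rotundity forces $k=\dim X-g$ and $\operatorname{td}(z_J,w_J)=g_J$. Under the stronger hypothesis, $J$ is therefore empty. ∎

## 3. The limit problem

Let $L\subseteq\mathfrak a$ be a complex subspace of dimension $c\ge1$ with $\operatorname{pr}_iL\ne0$ for all $i$. Put $d=g-c$. Let $\omega$ be the invariant holomorphic $d$-form on $A$ induced by a volume form on $\mathfrak a/L$.

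**Proposition 3.1.** *Let $W\subseteq A$ be an irreducible $d$-dimensional subvariety with $\omega|_W\ne0$. Let $Z\subseteq A$ be Zariski closed of dimension less than $d$. Then $\exp L$ meets $W\setminus Z$.*

Step 1 below is essentially the theorem of [G1], whose positivity idea we use. We include a proof because $W$ need not generate $A$.

*Proof.* **Step 1: $W-\exp L=A$.** Let $\widetilde W\to W$ be a resolution. Define $G(v,w)=w-\exp v$ on $L\times\widetilde W$. Let $Q_R\subset L$ be a real cube of integer side $R$. Let $n_R(a)$ count the points of $G^{-1}(a)$ in $Q_R\times\widetilde W$. For Haar probability measure on $A$, change of variables gives
$$\int_A n_R(a)\,da=\kappa R^{2c},$$
where $\kappa$ is a positive multiple of $\int_W|\omega|^2>0$.

For $b$ in a bounded fundamental domain of $\exp$, consider the homotopy
$$G_b(s,v,w)=G(v,w)+\exp(sb),\qquad (s,v,w)\in[0,1]\times Q_R\times\widetilde W.$$
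Almost every $a$ is a regular value of $G_b$ and of its restriction to every face. For such $a$, the preimage is a compact oriented one-manifold.

This one-manifold has $n_R(a)$ boundary points at $s=0$ and $n_R(a-\exp b)$ at $s=1$. Since $G$ is holomorphic, all the points at one end have the same sign, and the two ends have opposite signs.

The remaining boundary points lie over $\partial Q_R$, which consists of $O(R^{2c-1})$ unit cubes. Over each cube they form, after translation, a finite member of a fixed $\mathbb R_{\rm an}$-definable family. Uniform finiteness gives
$$|n_R(a)-n_R(a-\exp b)|\le CR^{2c-1}$$
for almost every $(a,b)$. Averaging over $b$ yields $n_R(a)\ge\kappa R^{2c}-CR^{2c-1}$ for almost every $a$. For large $R$, the compact set $W-\exp Q_R$ thus has full measure, so it equals $A$.

**Step 2: the closure $\mathbb T$ of $\exp L$ is not contained in $Z+\exp L$.** Let $\mathfrak t$ be the real Lie algebra of $\mathbb T$, and let $\mathfrak h$ be its complex span. Put $Y=\mathfrak h\cap\exp^{-1}Z$. If the assertion fails, then $\mathfrak t\subseteq Y+L$.

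Write $Y$ as a countable union of connected complex manifolds on which the map to $\mathfrak h/L$ has constant rank. Since $\mathfrak t/L$ spans $\mathfrak h/L$ over $\mathbb C$, a complex submanifold of positive codimension meets $\mathfrak t/L$ in a null set. So some piece $Y_0$ maps submersively to $\mathfrak h/L$. In particular, $\dim Y_0\ge\dim\mathfrak h-c$.

Let $I$ be the set of $i$ for which $z_i$ is nonconstant on $Y_0$, and let $J=[m]\setminus I$. Then $\mathfrak h\subseteq L+\mathfrak a_I$, so
$$\operatorname{pr}_J\mathfrak h=\operatorname{pr}_J\mathfrak t=\operatorname{pr}_JL.$$
The real subtorus $\operatorname{pr}_J\mathbb T$ therefore has a complex Lie algebra, and is an abelian subvariety. It projects nontrivially to each factor of $A_J$, so it equals $A_J$. Hence $\dim(\mathfrak h\cap\mathfrak a_I)=\dim\mathfrak h-g_J$.

Since $Y_0$ lies in a translate of $\mathfrak h\cap\mathfrak a_I$, Ax's theorem gives
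$$\dim Z\ge g_I+\dim Y_0-\dim(\mathfrak h\cap\mathfrak a_I)\ge g-c=d.$$
This is a contradiction.

**Step 3.** Enlarge $Z$ to contain the singular points of $W$ and the zeros of $\omega|_W$. By Step 2, choose $a\in\mathbb T\setminus(Z+\exp L)$. By Step 1, write $a=w-\exp v$ with $w\in W$ and $v\in L$.

Then $w\notin Z$, so $G$ is a local biholomorphism at $(v,w)$. Thus $(W\setminus Z)-\exp L$ contains a neighbourhood of $a$. That neighbourhood contains a point of $\exp L$, which proves the proposition. ∎

## 4. Nonstandard families

Fix a nonprincipal ultrafilter on $\mathbb N$. We write ${}^*X$ for ultrapowers and use transfer for internal objects. Let $\mathcal O\subset{}^*\mathbb C$ be the valuation ring of finite numbers, and let $\mu$ be its ideal of infinitesimals. We write $\operatorname{st}$ for standard part and $\approx$ for infinitesimal closeness.

A set or map is *tame* if it is definable with parameters in the ultrapower of $\mathbb R_{\rm an}$. The restriction of $\exp$ to a ball of finite radius is tame for any centre $z_0$, because we may use $\exp z_0$ as a parameter. A *standard ball* is the ultrapower of an ordinary open ball in $\mathbb C^e$. When $e=0$, it is a point.

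Standard parts of tame sets are closed and definable, and taking standard part does not increase dimension [vdD]. This has the following consequence.

**(T)** *If a tame subset of ${}^*\mathbb C^e$ has real dimension less than $2e$, then every standard ball contains a standard ball disjoint from it.*

In particular, a tame map on a standard ball is $C^1$ on a smaller standard ball.

**Lemma 4.1.** *Let $f\not\equiv0$ be tame and holomorphic on a standard ball. On a smaller standard ball, with centre $x_0$, the function $f/f(x_0)$ and its reciprocal are bounded by a standard constant. Moreover, $f(x)/f(x_0)\approx1$ whenever $x\approx x_0$.*

*Proof.* We may assume $f$ is nonconstant. By (T), we may also assume that $\operatorname{Re}f$ never vanishes. A branch of $\log f$ then has bounded imaginary part. The Borel–Carathéodory inequality bounds $\log f-\log f(x_0)$ on the concentric ball of half the radius. The last assertion follows from Cauchy's estimates. ∎

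Keep $L,c,d$ as in Section 3, and let $\lambda:\mathbb C^c\to L$ be a linear isomorphism.

**Proposition 4.2.** *Let $X$ be a smooth variety. Let $\mathcal Z\subset\mathcal W\subseteq X\times A$ be Zariski closed, with $\mathcal W$ irreducible. Assume that, for every $x\in X$:*

- *$\mathcal W_x$ is nonempty of pure dimension $d$, and $\dim\mathcal Z_x<d$;*
- *every component $W'$ of $\mathcal W_x$ satisfies $\dim\operatorname{pr}_IL+\dim\operatorname{pr}_IW'\ge g_I$ for all $I$.*

*Let $\xi$ and $z$ be internal holomorphic maps to ${}^*X$ and ${}^*\mathfrak a$, defined on a ball of infinite radius about $0\in{}^*\mathbb C^c$. Suppose that for all finite $v$,*
$$z(v)-z(0)\approx\lambda(v),\qquad \operatorname{st}\mathcal W_{\xi(v)}=\operatorname{st}\mathcal W_{\xi(0)},\qquad \operatorname{st}\mathcal Z_{\xi(v)}=\operatorname{st}\mathcal Z_{\xi(0)}.$$
*Then $(\xi(v),\exp z(v))\in{}^*(\mathcal W\setminus\mathcal Z)$ for some finite $v$.*

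*Proof.* Represent $\xi,z$ by sequences $\xi_\nu,z_\nu$. Put
$$W_{\nu,v}=\mathcal W_{\xi_\nu(v)}-\exp z_\nu(0),$$
and define $Z_{\nu,v}$ in the same way. These varieties have bounded degree. By compactness of Chow varieties, the cycles $[W_{\nu,0}]$ converge along the ultrafilter to an effective $d$-cycle $W_\infty$. Their supports converge in the Hausdorff metric. Likewise, $Z_{\nu,0}$ converges to an algebraic set $Z_\infty$ of dimension less than $d$. By hypothesis, $W_{\nu,v}$ and $Z_{\nu,v}$ have these same Hausdorff limits, uniformly for $v$ in compact sets.

Apply Lemma 2.1 to $L\times W'_{\rm reg}$, for a component $W'$ of $W_{\nu,0}$. It gives $\omega|_{W'}\ne0$, so $\int_{W_{\nu,0}}|\omega|^2>0$. This integral depends only on the homology class, and only finitely many classes occur. Therefore $\int_{W_\infty}|\omega|^2>0$. Choose a component $W$ of $W_\infty$ with $\omega|_W\ne0$.

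By Proposition 3.1, there is $v_0$ such that $w_0=\exp\lambda(v_0)$ is a smooth point of $W$ at which $\omega|_W\ne0$, and such that $w_0$ lies outside $Z_\infty$ and the other components of $W_\infty$.

Choose a complement $L'$ to $L$, and exponential coordinates $(x,y)\in L\times L'$ centred at $w_0$. Locally, $W$ is a graph $x=f(y)$.

The analytic set $\{(v,w):w\in W_{\nu,v}\}$ has pure dimension $c+d$: it is the preimage of a codimension-$c$ subvariety of a manifold, and its fibres have dimension $d$. Fix a suitably small product neighbourhood of $(v_0,w_0)$. By Hausdorff convergence, for almost all $\nu$ this analytic set is there a nonempty proper branched cover of the $(v,y)$-domain, and it avoids the sets $Z_{\nu,v}$.

On this cover, the map
$$(v,x,y)\longmapsto(x,y)-\bigl(z_\nu(v)-z_\nu(0)-\lambda(v_0)\bigr)$$
is uniformly close to $(f(y)-\lambda(v-v_0),\,y)$. The latter is the covering projection followed by a biholomorphism onto a neighbourhood of $0$, so it has positive degree at $0$. The former therefore has a zero for almost all $\nu$. These zeros give the required $v$. ∎

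## 5. Choosing a block of equations

An *$\mathcal O$-lattice* in ${}^*\mathbb C^e$ is a finitely generated spanning $\mathcal O$-submodule. It is free, and every finite generating set contains a basis.

For such a lattice $N$ and a vector $a$, let $[a]_N$ be the image of $N\cap\mathcal Oa$ in the complex vector space $N/\mu N$. It is zero if $a\in\mu N$, and is a line otherwise.

Let $(a_\zeta)$ be a finite family of vectors, where each index $\zeta$ has a *colour* in a finite set $R$. For $I\subseteq R$, let $P_I(N)$ be the sum of the $[a_\zeta]_N$ whose colour lies in $I$.

Let $c:2^R\to\mathbb Z_{\ge0}$ satisfy $c(\emptyset)=0$ and be *supermodular*:
$$c(I)+c(J)\le c(I\cap J)+c(I\cup J).$$
Call $N$ *admissible* if $\dim P_I(N)\ge c(I)$ for all $I$.

**Lemma 5.1.** *Suppose $\mathcal O^e$ is admissible. There are an admissible lattice $N$, generated by $\mathcal O^e$ and scalar multiples of the $a_\zeta$, and a nonempty $T\subseteq R$ such that:*

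1. *$a_\zeta\in N$ whenever the colour of $\zeta$ lies in $T$;*
2. *$\dim P_T(N)=c(T)$;*
3. *either $T$ is a singleton and $c(T)=0$, or $P_{\{i\}}(N)\ne0$ for every $i\in T$.*

*Proof.* Among admissible lattices of the stated form, choose $N$ minimizing
$$\#\{\zeta:a_\zeta\notin N\}+\#\{\zeta:a_\zeta\notin\mu N\}.\tag{5.1}$$

Call $I$ *tight* if $\dim P_I(N)=c(I)$. If $I$ and $J$ are tight, then
$$\dim P_{I\cap J}+\dim P_{I\cup J}\le\dim P_I+\dim P_J\le c(I\cap J)+c(I\cup J).$$
Admissibility forces equality throughout. Hence $I\cap J$ is tight and $P_I\cap P_J=P_{I\cap J}$.

Consider an enlargement $N'=N+\mathcal Ob$ with $b\notin N$. There is a basis $b_1,\dots,b_e$ of $N$ with $b=\beta b_1$ and $\beta$ infinite. Then $b,b_2,\dots,b_e$ is a basis of $N'$. After forgetting the first coordinate in the two residue spaces, the image of $P_I(N)$ is contained in that of $P_I(N')$.

Consequently, $\dim P_I$ drops by at most one in passing from $N$ to $N'$. It does not drop if $\bar b_1\notin P_I(N)$. Nor does it drop if $\bar b\in P_I(N')$.

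Suppose no nonempty set is tight. Then some $a_\zeta\notin\mu N$. Take $b=sa_\zeta$ with $s$ infinite. The lattice $N'$ is admissible, and (5.1) decreases. This contradicts the choice of $N$.

So there is a minimal nonempty tight set $T$, and (2) holds for it. If $P_{\{i\}}=0$ for some $i\in T$, then $\{i\}$ is tight, so $T=\{i\}$ and $c(T)=0$. This proves (3).

Suppose $a_\zeta\notin N$ for some $\zeta$ of colour $i\in T$. Take $b=a_\zeta$. We check that $N'$ satisfies the admissibility inequality for each $I$.

- If $I$ is not tight, a drop of one is allowed.
- If $i\in I$, then $\bar b\in P_I(N')$, so there is no drop.
- If $I$ is tight and $i\notin I$, then $I\cap T=\emptyset$ by minimality. Thus $P_I\cap P_T=0$. Since $\bar b_1\in P_T(N)$, we have $\bar b_1\notin P_I(N)$, so there is no drop.

Again $N'$ is admissible and (5.1) decreases. This contradiction proves (1). ∎

## 6. The main case

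**Theorem 6.1.** *Suppose that $\dim V=g$, that $z$ is nonconstant on $V$, and that*
$$\operatorname{td}(z_I,w_I)>g_I\qquad\text{for }\emptyset\ne I\ne[m].$$
*Then the exponential points are Zariski dense in $V$.*

We assume these hypotheses throughout the section. All function fields below are subfields of $\mathbb C(V)$. A *model* of such a field is a smooth irreducible variety with that function field, on which the indicated generators are morphisms.

### 6.1. Ordering the factors

We first put the system in triangular form. A triangular form is also the starting point of [As].

**Lemma 6.2.** *There are a partition $[m]=I_1\sqcup\dots\sqcup I_s$ and, for each $i$, a tuple $y_i$ of $d_i$ coordinates on $\mathfrak a_i$, with the following properties. Put $I_{s+1}=\emptyset$, $K_0=\mathbb C$, and*
$$U_\ell=\bigcup_{j\le\ell}I_j,\quad K_\ell=\mathbb C(z_{U_\ell},w_{U_{\ell-1}}),\quad y^{(\ell)}=(y_i)_{i\in I_\ell},\quad e_\ell=\sum_{i\in I_\ell}d_i.$$
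*Then:*

1. *$\operatorname{td}K_\ell=g_{U_{\ell-1}}+e_\ell$;*
2. *$y^{(\ell+1)}$ is algebraically independent over $K_\ell$;*
3. *$\operatorname{td}(w_I/K_\ell(y^{(\ell+1)}))\ge\sum_{i\in I}(g_i-d_i)$ for $I\subseteq I_\ell$;*
4. *$K_{\ell+1}$ is algebraic over $K_\ell(y^{(\ell+1)},w_{I_\ell})$.*

*Proof.* Let $E_i$ be an indexed family of $2g_i$ functions: the $g_i$ coordinates of $z_i$, and $g_i$ elements of $\mathbb C(w_i)$ that include a transcendence basis of that field. The rank of $\bigcup_{i\in I}E_i$ in the algebraic matroid is at least $g_I$. By Rado's independent transversal theorem [Ra], some transcendence basis of $\mathbb C(V)$ contains exactly $g_i$ members of each $E_i$.

Give weight $\gamma=1$ to the $z$-coordinates and $\gamma=0$ to the other members. Choose such a basis $\mathcal B$ of maximal weight. It is a maximum-weight common basis of the algebraic matroid and a partition matroid.

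Frank's weight-splitting theorem [Fr] gives integer weights with $\gamma=\gamma_1+\gamma_2$ such that $\mathcal B$ maximizes $\gamma_1$ among bases of the first matroid and $\gamma_2$ among bases of the second. So we can choose integers $\pi_i$ with $\gamma_2\ge\pi_i$ on $\mathcal B\cap E_i$ and $\gamma_2\le\pi_i$ on $E_i\setminus\mathcal B$.

Put $h=\pi_i-\gamma$ on $E_i$. Then $\mathcal B$ minimizes $h$ among all bases of the algebraic matroid. Hence $\mathcal B\cap\{h\le\ell\}$ is a basis of $\{h\le\ell\}$ for every $\ell$.

Add a common constant to the $\pi_i$ so that all $\pi_i\ge2$. Set $I_\ell=\{i:\pi_i=\ell+1\}$, and let $y_i$ consist of the $z$-coordinates in $\mathcal B\cap E_i$.

Then $\mathcal B\cap\{h\le\ell\}$ is a transcendence basis of $K_\ell$. The members of $\mathcal B$ with $h=\ell+1$ are $y^{(\ell+1)}$ together with $g_i-d_i$ functions of $w_i$ for each $i\in I_\ell$. All four assertions follow. ∎

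We prove the following statement by induction on $\ell=1,\dots,s+1$.

**$\mathbf P(\ell)$.** *For every model $X$ of $K_\ell$ there is $r>0$ such that $y^{(\ell)}$ maps*
$$\{x\in X:\delta_{U_{\ell-1}}(x)=0,\ |z_{U_{\ell-1}}(x)|\le r\}$$
*onto a Euclidean dense subset of $\mathbb C^{e_\ell}$.*

Statement $\mathbf P(1)$ follows from Lemma 6.2(2). Statement $\mathbf P(s+1)$ says that every model of $\mathbb C(V)$ contains an exponential point, which is Theorem 6.1.

Fix $\ell\le s$ and assume $\mathbf P(\ell)$. Write $S_0=U_{\ell-1}$, $U=U_\ell$, $p=y^{(\ell+1)}$ and $k=e_{\ell+1}$. For $S_0\subseteq S\subseteq U$ and $I\subseteq U\setminus S$, put
$$F_S=\mathbb C(z_U,w_S,p),\qquad c_S(I)=g_I-\operatorname{td}(w_I/F_S).$$
The function $c_S$ is nonnegative and supermodular. For disjoint $I,T$ it satisfies
$$c_{S\cup T}(I)=c_S(I\cup T)-c_S(T).\tag{6.1}$$

By Lemma 6.2(4), every model of $K_{\ell+1}$ has a dense open subset that maps onto a model of $F_U$. It therefore suffices to prove the conclusion of $\mathbf P(\ell+1)$ for a given model $X_U$ of $F_U$. We may shrink this model.

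### 6.2. Models and charts

By descending induction on $|S|$, choose models $X_S$ of $F_S$ with the following properties.

**(M1)** The map $\delta_S$ is a submersion on $X_S$.

**(M2)** For nonempty $T\subseteq U\setminus S$, let $\mathcal W\subseteq X_S\times A_T$ be the closure of the image of $V$. There is a closed $\mathcal Z\subsetneq\mathcal W$ such that $\mathcal W\setminus\mathcal Z$ is an open subset of $X_{S\cup T}$. For every $x\in X_S$:

- $\mathcal W_x$ is nonempty of pure dimension $g_T-c_S(T)$;
- $\mathcal Z_x$ has smaller dimension;
- each component of $\mathcal W_x$ has image of dimension $g_I-c_S(I)$ in $A_I$, for all $I\subseteq T$.

Moreover, the fibres of $\mathcal W$, and of each component of $\mathcal Z$, are described by Chow forms whose coefficients are regular functions on $X_S$ without common zeros.

**(M3)** If $c_S(\{i\})=0$, then at every point of $X_S$ each $dz_j$, for $j\in S\cup\{i\}$, is nonzero on $\ker d\delta_S$.

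Here is why these choices are possible. Property (M1) follows from Lemma 2.1.

For (M2), choose $\mathcal Z$ large enough that its complement is an open subset of $X_{S\cup T}$, is smooth over $X_S$, and maps with generic rank to every $X_S\times A_I$. Then shrink $X_S$ so that the assertions about $\mathcal Z_x$ and the Chow forms hold. Every component of $\mathcal W_x$ has at least the generic fibre dimension, so it meets the complement of $\mathcal Z$. The remaining assertions follow.

For (M3), first note that $S\cup\{i\}\ne[m]$. Otherwise we would have $\operatorname{td}(z,w_S)=g-g_i=g_S$, contrary to the hypotheses of Theorem 6.1. The second part of Lemma 2.1 therefore applies to $X_S\times A_i$, which is a model of $F_{S\cup\{i\}}$. The kernel of $d\delta_{S\cup\{i\}}$ projects isomorphically onto $\ker d\delta_S$. So (M3) holds after shrinking $X_S$.

The set $M_S=\{x\in X_S:\delta_S(x)=0\}$ is a complex manifold of dimension $e(S)=\operatorname{td}F_S-g_S$, if nonempty. We have $e(S\cup T)=e(S)-c_S(T)$.

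An *$S$-chart* is a tame holomorphic immersion $\Phi$ from a standard ball in ${}^*\mathbb C^{e(S)}$ to ${}^*M_S$. Given an infinite $H>0$, form the covectors
$$a_\zeta(x)=H^{-1}d(\zeta\circ\Phi)(x).$$
Here $\zeta$ ranges over the coordinates of $\mathfrak a_i$ for $i\in U\setminus S$, and has colour $i$.

The chart is *good* if, for some infinite $H$, the lattice $\mathcal O^{e(S)}$ is admissible for these covectors and for $c_S$ at every point $x$ of the ball.

Up to shrinking the ball, it suffices to check goodness at points infinitely close to the centre $x_0$. To see this, let $C_n(x)$ be the following internal statement: for each $I$, there are $c_S(I)$ covectors with colours in $I$ and norms at least $1/n$, whose normalized wedge product has norm at least $1/n$. Admissibility at $x$ means that $C_n(x)$ holds for some finite $n$. If admissibility holds for all $x\approx x_0$, then "$C_n(x)$ for all $|x-x_0|<1/n$" holds for every infinite $n$. By underspill, it holds for some finite $n$.

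### 6.3. Solving one block

**Proposition 6.3.** *Let $S\ne U$, and let $\Phi$ be a good $S$-chart. There are a nonempty $T\subseteq U\setminus S$ and a good $(S\cup T)$-chart $\Phi'$ such that every value of $(z_U,p)\circ\Phi'$ is a value of $(z_U,p)\circ\Phi$.*

*Proof.* Write $e=e(S)$ and $h_\zeta=\zeta\circ\Phi/H$.

**Step 1: change of coordinates.** Let $\mathcal H$ consist of the coordinate functions $x_1,\dots,x_e$ and the functions $h_\zeta$. Consider the Jacobians of all $e$-tuples from $\mathcal H$, and the pullbacks by $\Phi$ of all the Chow coefficients in (M2). Apply Lemma 4.1 to those of these finitely many functions that are not identically zero. Translate the resulting centre to $0$.

Apply Lemma 5.1 to the covectors $a_\zeta(0)$, obtaining $N$ and $T$. The lattice $N$ has a basis $s_j\,dh_j(0)$, with $h_j\in\mathcal H$ and $s_j\in{}^*\mathbb C$. Put
$$u_j=s_j(h_j-h_j(0)).$$
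By Cramer's rule, each $\partial h/\partial u_j$ with $h\in\mathcal H$ is a constant times a ratio of two of our Jacobians. It is therefore either identically zero or within a standard factor of its value at $0$ throughout the ball. In the second case, its ratio to that value is infinitely close to $1$ for $x\approx0$.

Since $dx_i(0)\in N$, the matrix $\partial x/\partial u$ is bounded by a standard constant. Lifting radial segments gives an inverse branch $x(u)$ on a standard ball about $0$. This branch is tame, because its graph is a connected component of a tame set. It sends infinitesimal points to infinitesimal points.

Replace $\Phi$ by $\Phi\circ x(u)$. In the new coordinates $N=\mathcal O^e$, and the following hold.

- The lines $[a_\zeta(u)]_N$ are independent of $u\approx0$.
- The standard parts of $\mathcal W_{\Phi(u)}$ and $\mathcal Z_{\Phi(u)}$ are independent of $u\approx0$, since their Chow points vary infinitesimally.
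- The map $\varphi(u)=\bigl(z_T(\Phi(u))-z_T(\Phi(0))\bigr)/H$ is bounded by a standard constant, by Lemma 5.1(1).

**Step 2: the limiting linear space.** Put $c=c_S(T)$. The linear map $\operatorname{st}d\varphi(0)$ has rank $\dim P_T=c$. After a standard linear change of coordinates, write $u=(u',u'')\in{}^*\mathbb C^c\times{}^*\mathbb C^{e-c}$, so that
$$\operatorname{st}d\varphi(0)(u',u'')=\lambda(u')$$
with $\lambda$ injective. Then $P_T$ is spanned by the components of $du'$. The image $L$ of $\lambda$ satisfies
$$\dim\operatorname{pr}_IL=\dim P_I\ge c_S(I)\qquad(I\subseteq T).\tag{6.2}$$

Choose an infinite $\rho>0$ such that $\rho^2/H$ and $\rho\,|\partial_{u''}\varphi(0)|$ are infinitesimal. Put $\theta(v,t)=(v/H,\rho t/H)$. By Cauchy's estimates and Taylor's formula, for finite $v,t$ we have
$$z_T(\Phi(\theta(v,t)))-z_T(\Phi(0))\approx\lambda(v).\tag{6.3}$$
Define
$$\Psi(v,t)=\bigl(\Phi(\theta(v,t)),\ \exp z_T(\Phi(\theta(v,t)))\bigr).$$
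By (6.3), $\Psi$ is tame on balls of finite radius about $0$.

**Step 3: solving the equations.** Suppose first that $c=0$. Then $T=\{i\}$, there is no variable $v$, and $\mathcal W=X_S\times A_i$. The map $\Psi$ parametrizes an $e$-dimensional piece of a fibre of $\delta_{S\cup T}$. By (M3) and the transfer of (2.1), its Zariski closure has dimension at least
$$g_{S\cup T}+e=\dim\mathcal W.$$
So $\Psi^{-1}({}^*\mathcal Z)$ is a proper analytic subset of the unit ball. By (T), it misses a standard ball. Let $\Phi'$ be the restriction of $\Psi$ to that ball.

Now suppose $c>0$. By Lemma 5.1(3), $L$ projects nontrivially to each factor of $\mathfrak a_T$. By Step 1, (M2), (6.2) and (6.3), Proposition 4.2 applies in $A_T$ for each $t$ in the unit ball. It gives a finite $v$ with $\Psi(v,t)\in{}^*(\mathcal W\setminus\mathcal Z)$.

By underspill, one standard bound on $|v|$ works for all these $t$. The set of solutions within that bound is tame. Definable choice and (T) give a tame solution $v(t)$ that is $C^1$ on a standard ball. Put $\Phi'(t)=\Psi(v(t),t)$.

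This map takes values in ${}^*M_{S\cup T}$, which has dimension $e-c$. It has a local holomorphic left inverse: project to ${}^*M_S$, invert $\Phi\circ\theta$ locally, and take the $t$-coordinate. Since the dimensions agree, $d\Phi'$ is the inverse of a complex-linear isomorphism. Thus $\Phi'$ is a holomorphic immersion. In particular, $v(t)$ is holomorphic and bounded, so $dv$ is finite on a smaller standard ball.

**Step 4: goodness.** Use $\rho$ as the scale for $\Phi'$. The new covectors are
$$a'_\zeta(t)=a_\zeta\bigl(\theta(v(t),t)\bigr)\circ(dv/\rho,\ \mathrm{id}).$$
The argument $\theta(v(t),t)$ and the matrix $dv/\rho$ are both infinitesimal. Hence, whenever the old line $[a_\zeta]$ has nonzero restriction to $\{u'=0\}$, that restriction is the new line $[a'_\zeta]$.

The kernel of restriction is $P_T$. For $I\subseteq U\setminus(S\cup T)$, equation (6.1) now gives
$$\dim P'_I\ge\dim P_{I\cup T}-c\ge c_S(I\cup T)-c_S(T)=c_{S\cup T}(I).$$
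So $\Phi'$ is good. The assertion about $(z_U,p)$ holds by construction. ∎

### 6.4. Completing the induction

By Lemma 6.2(2), we may shrink $X_{S_0}$ to an open subset of $X\times\mathbb C^k$ that surjects onto a model $X$ of $K_\ell$. The manifold $\{\delta_{S_0}=0\}\subseteq X$ has dimension $e_\ell$, by Lemma 6.2(1).

The subset of this manifold supplied by $\mathbf P(\ell)$ is definable in $\mathbb R_{\rm an}$. Definable choice gives a section $\sigma$ of $y^{(\ell)}$ with values in this subset, of class $C^1$ on a dense open definable subset of $\mathbb C^{e_\ell}$. As in Step 3 above, $\sigma$ is a holomorphic immersion.

Fix an infinite $H$. By (T), the map $u\mapsto\sigma(Hu)$ is defined on the closure of some standard ball. On that closed ball, $|z_U(\sigma(Hu))|\le r^*$ for some $r^*\in{}^*\mathbb R$.

Let $D\subset{}^*\mathbb C^k$ be any internal open ball, with centre $p_0$ and radius $\varepsilon$. For $|\eta|<1$, put
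$$\Phi(u,\eta)=(\sigma(Hu),\ p_0+\varepsilon\eta).$$
The preimage of the complement of ${}^*X_{S_0}$ is a proper tame analytic subset. By (T), $\Phi$ restricts to an $S_0$-chart.

This chart is good. Indeed, the coordinates in $y^{(\ell)}$ give the independent covectors $du_j$, so Lemma 6.2(3) yields
$$\dim P_I\ge\sum_{i\in I}d_i\ge c_{S_0}(I).$$

Apply Proposition 6.3 until $S=U$. We obtain a point of ${}^*M_U$ with $p\in D$ and $|z_U|\le r^*$. The bound $r^*$ does not depend on $D$.

By transfer, there is a real $r$ such that every open ball in $\mathbb C^k$ contains $p(x)$ for some $x\in M_U$ with $|z_U(x)|\le r$. This proves $\mathbf P(\ell+1)$, and hence Theorem 6.1. ∎

## 7. Proofs of Theorems A, B and C

Pull $V$ back under an isogeny, identifying the Lie algebras, and take an irreducible component. The hypotheses are preserved, and exponential points map to exponential points. So we may assume $A=A_1\times\dots\times A_m$ as above. Condition $(*)$ then reads
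$$\operatorname{td}(z_J,w_I)>g_I\qquad\text{for all }I\subsetneq J\subseteq[m].$$

Write $V_I$ for the closure of the image of $V$ in $\mathfrak a_I\times A_I$. Call a nonempty proper subset $I$ *critical* if $\dim V_I=g_I$. We use two standard facts.

**Fibres.** Let $I$ be critical. For $x$ in a dense Zariski open subset $V_I^\circ$ of $V_I$, the fibre $V_x$ is nonempty. On each of its components, for $J,J'$ disjoint from $I$,
$$\operatorname{td}(z_J,w_{J'})=\operatorname{td}_V(z_{I\cup J},w_{I\cup J'})-g_I.$$
This follows from generic smoothness, as in (M2). Thus both $V_I$ and these components inherit rotundity from $V$. They also inherit $(*)$.

**Hyperplane sections.** If $\dim V>g$, a general hyperplane section $V'$ is irreducible by Bertini's theorem. For each of our finitely many projections $f$,
$$\dim f(V')=\min(\dim f(V),\dim V-1).$$
We may choose $V'$ not contained in a given proper closed subset of $V$.

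**Proof of Theorem B.** We use induction on $m$. Let $Z\subsetneq V$ be Zariski closed.

Suppose there is a critical $I$. By induction, choose an exponential point $x\in V_I^\circ$ with $V_x\not\subseteq Z$. Apply induction again to a component of $V_x$ not contained in $Z$. This gives an exponential point of $V\setminus Z$.

Suppose there is no critical set. Take general hyperplane sections until the dimension is $g$. The resulting variety is not contained in $Z$ and satisfies the hypotheses of Theorem 6.1. It therefore has an exponential point outside $Z$. ∎

**Proof of Theorem A.** For simple $A$, rotundity means $\dim V\ge g$, and $(*)$ means that $z$ is nonconstant. Apply Theorem B. ∎

**Proof of Theorem C.** (1) By Theorems A and B, we may assume that $m=2$ and that $(*)$ fails. Freeness makes both $z_1$ and $z_2$ nonconstant. After reordering, $\{1\}$ is therefore critical, and $z_2$ is algebraic over $\mathbb C(V_1)$.

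By Theorem A, $V_1^\circ$ contains an exponential point $x$. A component of $V_x$ has constant $z_2$ and dimension at least $g_2$. It thus equals $\{z_2\}\times A_2$, which contains an exponential point.

(2) We show by induction on $m$ that $\delta(V)$ has full measure. This set is measurable, being $\sigma$-compact. By taking hyperplane sections, assume $\dim V=g$.

Suppose there is no critical set. Then either $V=\{z\}\times A$, or Theorem 6.1 applies to every translate of $V$. In both cases $\delta(V)=A$.

Suppose $I$ is critical. By induction, $\delta_I(V_I)$ has full measure in $A_I$. So does $\delta_I(V_I^\circ)$, because $\dim(V_I\setminus V_I^\circ)<g_I$. For each $x\in V_I^\circ$, induction also shows that $\delta_{[m]\setminus I}(V_x)$ has full measure. Fubini's theorem completes the proof. ∎
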